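\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\T}{\mathbb T}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}\newcommand{\PP}{\mathbf P}\newcommand{\M}{\mathbf M}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}\newcommand{\cY}{\mathcal Y}
\newcommand{\sH}{\mathsf H}\newcommand{\sI}{\mathsf I}\newcommand{\sG}{\mathsf G}
\newcommand{\sR}{\mathsf R}\newcommand{\sD}{\mathsf D}\newcommand{\se}{\mathsf e}
\newcommand{\fh}{\mathfrak h}\newcommand{\ff}{\mathfrak f}\newcommand{\fm}{\mathfrak m}
\newcommand{\fd}{\mathfrak d}\newcommand{\Var}{\operatorname{Var}}
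\newcommand{\tr}{\operatorname{tr}}\newcommand{\Err}{\mathrm{Err}}
\newcommand{\wick}[1]{{:}#1{:}}

\title{The critical Stochastic Burgers Equation away from stationarity:\\
a superdiffusive Central Limit Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the two-dimensional Stochastic Burgers Equation (SBE) at an arbitrary
fixed coupling constant, regularised by discretising the direction transverse
to the drift. We start it from the flat datum or, more generally, from any
deterministic datum whose height function converges uniformly on the scale of
the fluctuations. We prove that, under the $(\log t)^{2/3}$-superdiffusive
scaling, the solution converges to the linear Stochastic Heat Equation with
the corresponding initial condition. The scaling limits known so far at fixed
coupling, for the SBE and for $2d$-ASEP, require the initial law to be
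absolutely continuous with respect to the invariant measure.

The main new tool is a bound on the Hessian of the expected height as a
function of the initial datum. It comes from Galilean invariance, holds for
\emph{every} datum, and has the size of the running coupling constant. With
it we derive an effective Hamilton--Jacobi equation out of equilibrium, and
show that the relative entropy contracts from one scale to the next.
\end{abstract}

\tableofcontents

\section{Introduction}

A singular SPDE is \emph{critical} when the scaling that preserves its linear
part also preserves its non-linearity. Among conservation laws, the basic
example is the Stochastic Burgers Equation in two dimensions,
\begin{equation}\label{e:formal}
\partial_tu=\tfrac12\Delta u+\lambda\,\partial_1(u^2)+\nabla\cdot\vec\xi .
\end{equation}
Van Beijeren, Kutner and Spohn \cite{BKS} proposed it as a model of driven
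diffusive systems and predicted a diffusivity of order $(\log t)^{2/3}$.
Bounds of this order, up to subleading corrections, were proved in \cite{Yau}
for ASEP and in \cite{DH} for the SBE. Cannizzaro, Moulard and Toninelli
\cite{CMT} then found the exact asymptotics for a mollified version of
\eqref{e:formal}, and proved that its large-scale limit is a linear Stochastic
Heat Equation. Their theorem has since been extended to general
non-linearities \cite{CKM} and to $2d$-ASEP \cite{Mou}.

These results rest on resolvent estimates in $L^2$ of the invariant measure.
They cover initial laws with a density with respect to that measure, and say
nothing about a given datum such as $u_0=0$. The behaviour away from
stationarity is singled out in \cite[Section 1.2]{CMT} as a long-term goal.
Here we determine it for the SBE on a torus of macroscopic size, with the
transverse direction discretised.

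The difficulty is already visible for the flat datum. At time $t$, the modes
that have not yet relaxed carry less energy than at equilibrium, and this
changes the current. Heuristically, the changes coming from all scales add up
to a shift of the height of order $(\log t)^{2/3}$, whereas the Gaussian
fluctuations of the height are of order $(\log t)^{1/6}$. The effect of the
initial datum is thus larger than the limit we are looking for by a factor
$\sqrt{\log t}$. One has to show that it is constant in space to the required
precision.

\subsection{The main results: large-scale limit and a uniform Hessian bound}

Fix $\lambda>0$. For a large integer $N$, set
\begin{equation}\label{e:scales}
\tau=N^2,\qquad \ell=\log\tau,\qquad
D=\Big(\frac3{2\pi}\Big)^{2/3}\lambda^{4/3}\,\ell^{2/3},\qquad L=N\sqrt D ,
\end{equation}
and let $\T=(\R/L\Z)\times(\Z/N\Z)$. We call the circles $\{x_2=j\}$
\emph{rows}. Let $\nabla_2$ and $\Delta_2$ be the discrete gradient and
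Laplacian in $x_2$, and $\Delta=\partial_1^2+\Delta_2$. Let $\xi_1,\xi_2$ be
independent space-time white noises, with the row averages of $\xi_2$ removed.
We consider
\begin{equation}\label{e:SBE}
\partial_tu=\tfrac12\Delta u+\lambda\,\partial_1(u^2)+\partial_1\xi_1+\nabla_2\xi_2 .
\end{equation}
Equivalently, $u=\partial_1h$, where the \emph{height} $h$ solves
\begin{equation}\label{e:KPZ}
\partial_th=\tfrac12\Delta h+\lambda\,\wick{(\partial_1h)^2}+\xi_1+\partial_1^{-1}\nabla_2\xi_2 .
\end{equation}
This is a system of one-dimensional KPZ equations with a linear coupling, so
no further regularisation is needed. The law $\mu$ of a spatial white noise
$\eta$ with its row averages removed is invariant for \eqref{e:SBE}.

For a trigonometric polynomial $\varphi$ on the unit torus $(\R/\Z)^2$, define
\[
U^N_t(\varphi)=\langle\varphi^N,u_{\tau t}\rangle,\qquad
\varphi^N(x)=(LN)^{-1/2}\varphi(x_1/L,x_2/N).
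\]
This is the scaling of \cite{CMT}, with their constant
$C_{\rm eff}(\lambda)$ absorbed in $L$. It measures heights in units of
$D^{1/4}$.

\begin{theorem}\label{th:CLT}
Let $\lambda>0$, $\sigma\in[0,1]$, and let $\fh$ be a continuous function on
the unit torus. Let $u$ solve \eqref{e:SBE} with
$u_0=\sigma\eta+\partial_1h_0^N$, where $\eta\sim\mu$ is independent of the
noise and the $h^N_0$ are deterministic continuous functions such that
\[
\sup_{x\in\T}\big|D^{-1/4}h_0^N(x)-\fh(x_1/L,x_2/N)\big|\xrightarrow[N\to\infty]{}0 .
\]
Then, for all times $t_1,\dots,t_n\ge0$ and trigonometric polynomials
$\varphi_1,\dots,\varphi_n$, the vector $(U^N_{t_i}(\varphi_i))_{i\le n}$
converges in law to $(U_{t_i}(\varphi_i))_{i\le n}$, where
\[
\partial_tU=\tfrac12\Delta U+\nabla\cdot\vec\xi,\qquad U_0=\sigma\eta+\partial_1\fh ,
\]
on the unit torus. Here $\eta$ and $\vec\xi$ are independent white noises, with
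the Fourier modes that are constant in $x_1$ removed.
\end{theorem}

The flat datum corresponds to $\sigma=0$ and $h_0^N=0$, and the stationary one
to $\sigma=1$ and $h_0^N=0$. For $\sigma<1$ the initial law is singular with
respect to $\mu$. No regularity of $h_0^N$ at small scales is assumed, and
$\lambda$ need not be small.

The second result is the estimate that makes the proof possible. Let
$p_t=e^{t\Delta/2}$, and let $z$ solve \eqref{e:SBE} with $\lambda=0$ and with
the same noise and initial datum as $u$. Then
\begin{equation}\label{e:v}
u=z+\partial_1v,\qquad v_t=\lambda\int_0^tp_{t-s}\wick{u_s^2}\,ds ,
\end{equation}
so that $v$ is the non-linear part of the height. For a smooth function $a$,
put
\[
V^t_a(u)=\E\big[\langle a,v_t\rangle\,\big|\,u_0=u\big].
\]

\begin{theorem}\label{th:Hess}
For all $L,N,t$, every initial datum $u$ and every smooth $a$, the map
$e\mapsto V^t_a(u+e)$ is differentiable on $L^2(\T)$ and
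\[
\|\nabla V^t_a(u+e)-\nabla V^t_a(u)\|_2\le2\lambda t\,\|a\|_\infty\|e\|_2 .
\]
If $a\ge0$, this map is convex.
\end{theorem}

In particular, the Hessian of $u_0\mapsto\E[U^N_1(\varphi)\,|\,u_0]$ is
$O(D^{-3/4})=O(\ell^{-1/2})$ at every point. This is the size of the running
coupling constant predicted by the Renormalization Group.

\subsection{Relation with the literature and future perspectives}

For critical equations, deterministic data have been handled in the weak
coupling regime, where $\lambda$ vanishes with the scale; see \cite{CSZ} for
the $2d$ KPZ equation. At fixed coupling, \cite{ABK} proves a quenched
superdiffusive limit for a linear equation with a random drift. We do not know
of an earlier fluctuation result for a critical singular SPDE at fixed coupling
that starts from data singular with respect to the invariant measure. In
dimension one, general data can be trapped between stationary heights. This is
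not possible here, because the rows of a stationary height are independent
Brownian bridges.

Several ingredients are borrowed. Section \ref{s:current} and Appendix
\ref{a:sums} adapt the splitting of the generator and the resolvent ansatz of
\cite{CMT}; we use them only at stationarity. The forward--backward martingale
estimate is that of \cite{GJ,KLO}. The use of entropy production goes back to
\cite{GPV}. It was applied to non-equilibrium fluctuations in \cite{CY} and,
for weakly asymmetric systems, in \cite{JM}. Galilean invariance, convexity and
comparison are familiar in the study of the one-dimensional Burgers equation
\cite{BQS,BCK,DGR}. The iteration in Section \ref{s:entropy} has the form of
Widman's hole-filling argument \cite{Wid}. What we believe to be new is Theorem
\ref{th:Hess}, the effective equation of Section \ref{s:effective}, and the
contraction argument built on them.

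The proof uses the comparison principle, convexity and exact Galilean
invariance, all of which hold for \eqref{e:SBE}. It does not cover the mollified
equation of \cite{CMT}, which has no comparison principle, nor ASEP, which has
no Galilean symmetry. These models remain open away from stationarity. We also
do not treat the whole plane or tightness in path space.

\subsection*{Organization of the paper}

Section \ref{s:prelim} describes the equation, proves Theorem \ref{th:Hess} and
gives a roadmap. Section \ref{s:stat} contains the estimates on the stationary
process. Section \ref{s:effective} derives the effective equation, Section
\ref{s:entropy} proves the relaxation of the entropy, and Section \ref{s:CLT}
proves Theorem \ref{th:CLT}.

\subsection*{Notations}

We fix $T\ge1$ and consider only times of order at most $T\tau$. Constants
$c,C$ may depend on $\lambda,T,\fh$ and on the macroscopic test functions, and
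$N$ is always large.

Let $e_k=|\T|^{-1/2}e^{ik\cdot x}$, where $|\T|=LN$, and let
$|k|^2=k_1^2+4\sin^2(k_2/2)$ be the symbol of $-\Delta$. The coordinates $u_k$
of a real field are taken in the corresponding real basis, and $\mu$ is the
standard Gaussian law on the coordinates with $k_1\ne0$. We write $\Pi_K$ for
the projection on $|k|\le K$, and call $f$ \emph{$K$-smooth} if $\Pi_Kf=f$. For
$K\ge1/N$ there are at most $CK^2|\T|$ such modes. Convolution by a kernel is
written by juxtaposition. For a random field $f$, we set
\[
\M[f]=|\T|^{-1}\,\E\int_\T f .
\]
For random variables, $\|\cdot\|_p$ is the $L^p$ norm, $p\ge2$. Finally, let
\[
\Lambda=\exp\big((\log\ell)^3\big),\qquad \Lambda'=\exp\big((\log\ell)^4\big).
\]
A quantity is \emph{negligible} if it is $O(\Lambda^C\Lambda'^{-c})$, and we
denote any such quantity by $\varepsilon_N$. Note that $\ell^C\le\Lambda$ and
that $e^{-cD^{1/4}}$ is negligible.

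\section{Preliminaries, novelties and roadmap}\label{s:prelim}

\subsection{The regularised equation}\label{s:equation}

We allow initial data $u_0=\partial_1h_0+c(x_2)$ with $h_0$ H\"older continuous.
The row constants $c$ are needed only in Theorem \ref{th:Hess} and Lemma
\ref{l:Breg}. For fixed $N$ we use two approximations.
\begin{itemize}
\item[(A)] Mollify the noise in $x_1$, and replace $\wick{u^2}$ by $u^2$ minus a
constant.
\item[(B)] Keep the noise, and replace $\wick{u^2}$ by
$\chi_m\wick{(\chi_mu)^2}$. Here the Wick product is relative to $\mu$, and
$\chi_m$ is the multiplier $\chi(k_1/m)$, with $\chi$ smooth, even, compactly
supported, $0\le\chi\le1$, and $\chi=1$ on $[-1,1]$.
\end{itemize}
We take from the one-dimensional theory the following fact. \emph{For a suitable
choice of the constant in {\rm(A)}, both approximations converge in
probability, locally uniformly for the height, to the same global solution. In
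{\rm(A)} the moments of the height converge as well.}

For systems of KPZ equations, local convergence of the two approximations to a
common limit is \cite[Theorems 1.1 and 1.2]{FH}. Our setting differs from theirs
in routine ways: the bounded linear term $\frac12\Delta_2h$, the row constants,
a transverse noise that is one derivative smoother than $\xi_1$, and a mollifier
with compact support in Fourier space. None of these affects their fixed point
argument, and we do not repeat it. For global existence and moments, let
$\hat h$ solve (A) without $\frac12\Delta_2h$, so that each row is a Cole--Hopf
solution. The maximum principle gives
$\|h_t-\hat h_t\|_\infty\le2\int_0^t\|\hat h_s\|_\infty ds$.

The solution inherits the following properties, the first two from (A) and the
third from (B).
\begin{itemize}
\item[(P1)] If the noises of two heights $h,h'$ agree on a set of rows, then on
these rows $\sup_{x_1}|h-h'|$ is a subsolution of
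$\partial_t=\frac12\Delta_2$. In particular the flow is a contraction for the
uniform norm, and it extends to continuous initial heights.
\item[(P2)] The value $v_t(x)$ is a jointly convex function of the initial datum
and the noise. Indeed, a convex combination of solutions of \eqref{e:KPZ} is a
supersolution.
\item[(P3)] The measure $\mu$ is invariant. The stationary process is invariant
under time reversal combined with $u\mapsto-u$, and for it $v$ is centred.
\end{itemize}
In (B) only finitely many modes interact. The generator is $\cL=\cS+\cA$, where
$\cS=\frac12\sum_k|k|^2(\partial_k^2-u_k\partial_k)$ and $\cA$ is antisymmetric
in $L^2(\mu)$. All computations with the generator are made in (B), uniformly in
$m$, and then passed to the limit.

\medskip\noindent\emph{Reduction of the initial datum.} By (P1), changing the
initial height by $\delta$ in the uniform norm changes $U^N_t(\varphi)$ by at
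most $CD^{-1/4}\delta$. It therefore suffices to prove Theorem \ref{th:CLT} for
\begin{equation}\label{e:datum}
u_0=\zeta+\partial_1\ff,\qquad \ff(x)=D^{1/4}\fh(x_1/L,x_2/N),\qquad\fh\text{ smooth},
\end{equation}
where $\zeta_k=\eta_k$ if $|k_1|>\ell^2$, and
$\zeta_k=(\sigma\vee\tau^{-5})\eta_k$ otherwise. Indeed, the primitive of
$\zeta-\sigma\eta$ is a Gaussian field with pointwise variance $O(\ell^{-2})$,
and its maximum over $\T$ is $O(\ell^{-1/2})$ in probability. The rows of
$\zeta$ are independent, and $\M[(\partial_1\ff)^2]\le C/\tau$. We write $\PP$
for the law of the process started from \eqref{e:datum}, and $\E_\mu$ for the
stationary expectation.

\subsection{Galilean invariance and proof of Theorem \ref{th:Hess}}

We drop the superscript $t$ and set
\[
\cB_a(u;e)=V_a(u+e)-V_a(u)-\langle\nabla V_a(u),e\rangle,\qquad
Q_b(u)=p_tb-\nabla V_{\partial_1b}(u).
\]
We prove Theorem \ref{th:Hess} together with a local version of it.

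\begin{lemma}\label{l:Breg}
Let $a\ge0$ and $g$ be smooth. With each $Q$ evaluated at $u+sg$,
\[
\int_0^1(1-s)\big(2\langle Q_{ag},g\rangle-\langle Q_{ag^2},1\rangle\big)ds
\le\frac{\cB_a(u;g)}{2\lambda t}\le\int_0^1(1-s)\langle Q_a,g^2\rangle\,ds .
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:Hess} and Lemma \ref{l:Breg}]
We work in (A), with smooth data. The derivative $q_te$ of $u_t$ in the
direction $e$ solves
\[
\partial_t(q_te)=\tfrac12\Delta q_te+2\lambda\,\partial_1(u\,q_te),\qquad q_0e=e .
\]
The map $q_t$ preserves positivity and mass. By parabolic smoothing, $q_te$ is
bounded by a polynomial in $\sup|u|$, which has all moments. We may therefore
differentiate under the expectation. By \eqref{e:v},
$\langle Q_b,e\rangle=\E\langle b,q_te\rangle$, so
$0\le Q_b\le\|b\|_\infty$ if $b\ge0$.

The second derivative $\ddot v$ of $v$ in the directions $e,e'$ solves
\[
\partial_t\ddot v=\tfrac12\Delta\ddot v+2\lambda u\,\partial_1\ddot v+2\lambda\,(q_te)(q_te'),\qquad\ddot v_0=0 .
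\]
Let $\mathsf K_x[e,e']=\E\,\ddot v_t(x)$. By the maximum principle,
$\mathsf K_x$ is a non-negative quadratic form. Since
$(q_te)^2\le q_t(e^2)\,q_t1$, we also have
\begin{equation}\label{e:CS}
\mathsf K_x[e,e]\le\mathsf K_x[e^2,1].
\end{equation}

The right hand side can be computed. On $\R\times(\Z/N\Z)$, let $\psi$ solve
$\partial_t\psi=\frac12\Delta\psi+2\lambda u\,\partial_1\psi$ with
$\partial_1\psi_0=e$. Then $\partial_1\psi_t=q_te$, and $\psi_t-p_t\psi_0$ is the
derivative of $v_t$ in the direction $e$. Now add a constant $c$ to $u_0$. The
noise is white in time and homogeneous in space, so the new solution has the law
of $c+u_t(x_1+2\lambda ct,x_2)$. Hence the new $\psi$ has the law of
$\psi_t(x_1+2\lambda ct,x_2)$. Differentiating its expectation at $c=0$ gives
\begin{equation}\label{e:Ward}
\mathsf K_x[e,1]=2\lambda t\,\E[q_te(x)].
\end{equation}

For $a\ge0$, \eqref{e:CS} and \eqref{e:Ward} give
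\[
0\le\nabla^2V_a[e,e]\le2\lambda t\,\langle Q_a,e^2\rangle\le2\lambda t\,\|a\|_\infty\|e\|_2^2 .
\]
For general $a$ we use $|\nabla^2V_a[e,e]|\le\nabla^2V_{|a|}[e,e]$. Next, expand
$\mathsf K_x[g-g(x)1,\,g-g(x)1]\ge0$, apply \eqref{e:Ward}, and integrate
against $a\ge0$. This yields
\[
\nabla^2V_a[g,g]\ge2\lambda t\big(2\langle Q_{ag},g\rangle-\langle Q_{ag^2},1\rangle\big).
\]
Taylor's formula gives both statements in (A). As the mollification is removed,
$V_a$ converges pointwise with uniformly Lipschitz gradients. The gradients
therefore converge weakly, and the statements pass to the limit.
\end{proof}

\subsection{Heuristics and roadmap}

Let $\bar v$ be $v$ averaged over a length slightly smaller than $\sqrt t$. We
show in Section \ref{s:effective} that, in a weak sense,
\begin{equation}\label{e:heur}
\partial_t\bar v\approx\tfrac12(D\partial_1^2+\Delta_2)\bar v+\lambda(\partial_1\bar v)^2 ,
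\end{equation}
with errors controlled by the entropy production. To see this, we couple $u_t$
with a white noise and expand the current around it. The first-order term is a
stationary quantity, and Theorem \ref{th:Hess} controls the remainder.

Convexity gives the a priori bound $\bar v=O(D)$. At this size the two terms on
the right of \eqref{e:heur} are comparable, so we cannot argue by perturbation.
Instead we use three facts.
\begin{enumerate}
\item The function $e^{2\lambda\bar v/D}$ is a subsolution of the heat equation.
\item The mean of $\bar v$ increases by the energy
$\lambda\int(\partial_1\bar v)^2$.
\item Fluctuations created at much earlier times average out, because distant
rows are independent.
\end{enumerate}
By the first two, the Jensen gap of $e^{2\lambda\bar v/D}$ decreases by a
multiple of the energy spent. By the third, the gap that is left is at most a
multiple of the energy spent. The gap therefore contracts. After a number of
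steps, the energy spent on each dyadic time scale is at most a power of
$\log\log\tau$. This is far below $D^{1/4}$, and the Central Limit Theorem
follows from a martingale argument.

\section{Estimates on the stationary process}\label{s:stat}

\subsection{Moment bounds and transverse locality}

\begin{lemma}\label{l:Ito}
At stationarity, for deterministic $a_s$,
\[
\Big\|\int_0^t\langle a_s,\wick{u_s^2}\rangle ds\Big\|_p\le Cp\Big(\ell\int_0^t\|a_s\|_2^2\,ds\Big)^{1/2}.
\]
In particular,
$\|\langle a,v_t\rangle\|_p\le Cp\,(\ell\int_0^t\|p_sa\|_2^2ds)^{1/2}$ and
$\|v_t(x)\|_p\le Cp\,\ell$.
\end{lemma}

\begin{proof}
Let $F_s=(-\cS)^{-1}\langle a_s,\wick{u^2}\rangle$. Adding the It\^o formulas for
the forward and the reversed process writes the integral as a sum of two
martingales \cite{GJ}. The rate of their quadratic variation is
$\sum_k|k|^2(\partial_kF_s)^2$. This is a non-negative quadratic form in a
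Gaussian field, with mean at most
$C\|a_s\|_2^2\,|\T|^{-1}\sum_{q_1\neq0}|q|^{-2}\le C\ell\|a_s\|_2^2$. The
Burkholder--Davis--Gundy inequality and hypercontractivity give the claim. For
the last bound, use $\int_0^tp_{2s}(0)\,ds\le C\ell$.
\end{proof}

The same argument gives the standard bound \cite{KLO}
\begin{equation}\label{e:KV}
\E_\mu\Big|\int_0^tF(u_s)\,ds\Big|^2\le Ct\,\langle F,(t^{-1}-\cS)^{-1}F\rangle_{L^2(\mu)} .
\end{equation}

\begin{lemma}\label{l:local}
Let $t\ge\ell^2$ and $R=\ell\sqrt t$, and start the process from $\mu$ or from
\eqref{e:datum}. Up to an error of $L^p$ norm at most $p\,\tau^{-100}$, $v_t(x)$
is a function of the initial datum and the noise in the rows within distance $R$
of $x_2$.
\end{lemma}

\begin{proof}
Resample the data in the other rows, and call $h'$ the new height. By (P1),
$\sup_{x_1}|h_t-h'_t|$ on the row $x_2$ is at most an average of the same
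quantity on the boundary rows at earlier times. The total weight of this average
is the probability that a random walk moves by $R-2$ before time $t$, which is
at most $e^{-c\ell^2}$.

The boundary values have $L^p$ norm at most $p\,\tau^C$. Indeed, at stationarity
each row of $h$ is a Brownian bridge plus a constant controlled by Lemma
\ref{l:Ito}, and (P1) compares any other solution with the stationary one. The
same argument applies when $\lambda=0$, and $v$ is the difference of the two
heights.
\end{proof}

\begin{lemma}\label{l:condvar}
Let $\ell^2\le t\le\tau/\ell^3$ and
$F=\langle a,v_t\rangle+\int_0^t\langle\psi_s,d\vec\xi_s\rangle$, where $a,\psi$
are deterministic and bounded by $1$. At stationarity,
\[
\big\|\Var(F|u_0)-\E_\mu\Var(F|u_0)\big\|_p\le Cp^3\,t\ell\,|\T|\,(\ell\sqrt t/N)^{1/2}.
\]
\end{lemma}

\begin{proof}
Split the rows into blocks of width between $R=\ell\sqrt t$ and $2R$, and write
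$F=\sum_\alpha F_\alpha$ by restricting $a$ and $\psi$ to the blocks. By Lemma
\ref{l:Ito}, $\|F_\alpha\|_p^2\le Cp^2t\ell LR$. By Lemma \ref{l:local}, we may
replace $F_\alpha$ by a function of the data in three consecutive blocks. Then
$\operatorname{Cov}(F_\alpha,F_{\alpha'}|u_0)$ vanishes unless the two blocks are
at distance at most two, and it depends on $u_0$ in at most five blocks. Thus
$\Var(F|u_0)$ is a sum of $O(N/R)$ variables with a bounded range of dependence,
each of $L^p$ norm at most $Cp^2t\ell LR$. The Marcinkiewicz--Zygmund inequality
concludes the proof.
\end{proof}

\subsection{The current and the linear response}\label{s:current}

Write $\hat f(k)=\int f\,\overline{e_k}$, and let $\beta_t$ be the Fourier
multiplier $\beta_t(k)=\E_\mu[\hat v_t(k)\overline{\hat u_0(k)}]$. The first
chaos component of $V^t_a$ is $\langle a,\beta_tu\rangle$.

\begin{proposition}\label{p:current}
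Uniformly over $\tau/\Lambda'\le t\le CT\tau$ and $t|k|^2\le\ell^{-2}$,
\begin{gather}
\E_\mu|\hat v_t(k)|^2=(1+o(1))\,tD,\qquad
\E_\mu\big|\E[\hat v_t(k)|u_0]\big|^2=o(tD),\label{e:var}\\
\beta_t(k)=\tfrac12\,ik_1\,tD\,(1+o(1)).\label{e:beta}
\end{gather}
The $o(1)$ in \eqref{e:beta} is real.
\end{proposition}

\begin{proof}
We follow \cite[Sections 3 and 4]{CMT}. Let
$\fm=\lambda\widehat{\wick{u^2}}(k)$ and $J_t=\int_0^t\fm(u_s)ds$. By Lemma
\ref{l:Ito}, $\E_\mu|J_t-\hat v_t(k)|^2\le Ct/\ell^3$. It is thus enough to
prove \eqref{e:var} for $J_t$.

\medskip\noindent\emph{Step 1: splitting the generator.} Identify the $n$-th
chaos with symmetric kernels $f(p_{1:n})$, with norm $(n!\sum|f|^2)^{1/2}$. Then
$\cA=\cA_++\cA_-$ with $\cA_-=-\cA_+^*$. Up to a phase and to the cut-off
factors,
\[
\cA_+f(p_{1:n+1})=\frac{2\lambda}{(n+1)\sqrt{|\T|}}\sum_{i<j}(p_i+p_j)_1\,f(p_i+p_j,p_{1:n+1\setminus\{i,j\}}).
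\]
For a configuration $p_{1:n}$, set
\[
\se=t^{-1}+\tfrac12\sum_i|p_i|^2,\qquad \se_1=\tfrac12\sum_ip_{i,1}^2 .
\]
The operator $t^{-1}-\cS$ is multiplication by $\se$. We write
$\|f\|_{\pm}=\|\se^{\pm1/2}f\|$.

The operator $\cA_+$ splits a momentum $p_i$ into $q$ and $p_i-q$. Call the
splitting \emph{sharp} if $|q|^2\wedge|p_i-q|^2>8\se$, where $\se$ is evaluated
before the splitting. Write $\cA_\pm=\cA_\pm^\sharp+\cA_\pm^\flat$ accordingly.
After a sharp splitting, the two new momenta are the two largest ones, so a
configuration arises from at most one sharp splitting. Hence, for a multiplier
$F$,
\begin{equation}\label{e:diag}
(\cA_+^\sharp)^*F\cA_+^\sharp=\sum_i\tfrac12p_{i,1}^2\,\Sigma_iF,\qquad
\Sigma_iF=\frac{4\lambda^2}{|\T|}\sum_{q\text{ sharp}}F(q,p_i-q,p_{1:n\setminus\{i\}}),
\end{equation}
where the sum includes the cut-off factors.

For the other part, there are at most $C|\T|\se$ values of $q$ that are not
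sharp, and a splitting reduces $\se$ and $\se_1$ by at most a factor $2$.
Cauchy--Schwarz over the pairs $i<j$ gives, on the $n$-th chaos,
\[
\|\cA_+^\flat f\|_-\le Cn\|\se_1^{1/2}f\|,\qquad
\|\se_1^{-1/2}\cA_+^\flat f\|\le Cn\|f\|_+ .
\]
Taking the adjoint of the second bound, we obtain
\begin{equation}\label{e:flat}
\|\cA_\pm^\flat f\|_-\le Cn\|\se_1^{1/2}f\| .
\end{equation}

\noindent\emph{Step 2: the ansatz.} For a large constant $\sD_*$, define
\[
\sD(\se)=\Big(\sD_*^{3/2}+\frac{3\lambda^2}{2\pi}\log_+\frac1\se\Big)^{2/3},\qquad
\cG=\big(\se+(\sD-1)\se_1\big)^{-1}.
\]
Lemma \ref{l:sums} in the Appendix states that
\begin{equation}\label{e:sums}
|\Sigma_i\cG-\sD|\le C,\qquad
\Sigma_i\big(\sD^{3/4}\se_1\cG^2\big)\le\tfrac34\sD^{3/4},\qquad
\Sigma_i\cG^2\le C/\se .
\end{equation}
Regard $\fm$ as a splitting of the single momentum $k$, with the factor $k_1$
omitted, and write $\fm=\fm^\sharp+\fm^\flat$. For this one-particle
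configuration, $\se\asymp t^{-1}$ and $\sD=(1+o(1))D$. Thus
$\|\fm^\flat\|_-\le C$ and
$\langle\fm^\sharp,\cG\fm^\sharp\rangle=\frac12\Sigma_1\cG=\frac12(1+o(1))D$.

Set $s_2=\cG\fm^\sharp$, $s_{n+1}=\cG\cA_+^\sharp s_n$ and $s=\sum_ns_n$. In (B)
the sum is finite, because $\se$ grows geometrically along sharp splittings. By
\eqref{e:diag} and the second bound in \eqref{e:sums},
$\|(\sD^{3/4}\se_1)^{1/2}s_n\|^2\le C(3/4)^nD^{3/4}$. Together with the third
bound, this gives
\begin{equation}\label{e:aniso}
\sum_nn^2\|\se_1^{1/2}s_n\|^2+t^{-1}\|s\|^2\le CD^{3/4}.
\end{equation}
The recursion for $s$ shows that the residual
$\mathfrak r=\fm-(t^{-1}-\cL)s$ equals
\[
\mathfrak r=\fm^\flat-\big[(\cA_+^\sharp)^*\cG\cA_+^\sharp-(\sD-1)\se_1\big]s+\cA_-^\sharp s_2+\cA^\flat s .
\]
By \eqref{e:diag} and \eqref{e:sums}, the bracket is a multiplier bounded by
$C\se_1$. The term $\cA_-^\sharp s_2$ lies in the first chaos and has norm at most
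$C|k_1|D$, so $\|\cA^\sharp_-s_2\|_-^2\le Ctk_1^2D^2\le C$. By \eqref{e:flat} and
\eqref{e:aniso}, $\|\mathfrak r\|_-^2\le CD^{3/4}$. Since $\cA$ is antisymmetric,
$\|s\|_+^2=\langle\fm^\sharp,\cG\fm^\sharp\rangle-\operatorname{Re}\langle\mathfrak r,s\rangle$.
Therefore $\|s\|_+^2=\frac12(1+o(1))D$.

It\^o's formula now gives
\[
J_t=M_t+s(u_0)-s(u_t)+\int_0^t(\mathfrak r+t^{-1}s)(u_{t'})\,dt' .
\]
Here $M$ is a martingale starting from $0$, and
$\E_\mu|M_t|^2=2t\langle s,-\cS s\rangle=(1+o(1))tD$. By \eqref{e:KV} and
\eqref{e:aniso}, the other terms have second moment $O(tD^{3/4})$. This proves
\eqref{e:var}.

\medskip\noindent\emph{Step 3: the response.} Let
$C(t')=\E_\mu[\fm(u_{t'})\overline{\fm(u_0)}]$, which is real by (P3). Express
$\hat u_0(k)$ by Duhamel's formula for the process reversed from time $t'$. Its
noise is independent of $u_{t'}$, and $\fm$ is orthogonal to the first chaos.
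Hence
\[
\E_\mu[\fm(u_{t'})\overline{\hat u_0(k)}]=ik_1\int_0^{t'}e^{-|k|^2s/2}\,C(t'-s)\,ds .
\]
It follows that $\beta_t(k)=ik_1\int_0^t\omega(t-t')C(t')\,dt'$, where
$\omega(y)=ye^{-|k|^2y/2}$. The second derivative of $\E_\mu|J_t|^2$ is $2C(t)$,
so two integrations by parts give
\[
\beta_t(k)=\frac{ik_1}2\Big(\E_\mu|J_t|^2+\int_0^t\omega''(t-t')\,\E_\mu|J_{t'}|^2dt'\Big).
\]
By Lemma \ref{l:Ito}, the integral is $O(|k|^2t^2\ell)=O(t/\ell)$. This proves
\eqref{e:beta}.
\end{proof}

\subsection{The trace of the Hessian}

By Theorem \ref{th:Hess}, $V_a^t$ has a bounded Hessian in the Sobolev sense
under $\mu$. Define
\[
\Theta(t)=|\T|^{-1}\,\E\tr\nabla^2V^t_1(\eta),\qquad\fd(t)=-|\T|^{-1}V_1^t(0),
\]
where the trace is over the modes with $k_1\ne0$. Thus $\fd(t)$ is the amount by
which the flat height lags behind the stationary one.

\begin{lemma}\label{l:trace}
We have $\int_0^t\Theta\le\frac1{2\lambda}\E_\mu|\hat v_t(0)|^2$ and
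$0\le\fd(t)\le\frac2t\int_0^t\Theta$. In particular $\fd(t)\le C\ell$, and
$\fd(t)\le CD$ if $t\ge\tau/\Lambda'$.
\end{lemma}

\begin{proof}
Let $W_m(u)=\int\wick{(\chi_mu)^2}$ and
$\theta_m(t)=\E_\mu[W_m(u_0)\int v_t]$. Gaussian integration by parts gives
$\theta_m(t)=\E\tr(\chi_m^2\nabla^2V_1^t)$. The process $\int v_t$ is an additive
functional, so (P3) gives
$\E_\mu[W_m(u_s)\int v_t]=\theta_m(s)+\theta_m(t-s)$ for $s\le t$. Integrate
over $s$. By \eqref{e:KV}, $\lambda\int_0^tW_m(u_s)ds\to\int v_t$ in $L^2$, and
the first claim follows from Fatou's lemma.

Jensen's inequality gives $V^t_1(0)\le\E V^t_1(\eta)=0$. By convexity,
\[
V^t_1(\eta-\Pi_K\eta)\ge V^t_1(\eta)-\langle\nabla V^t_1(\eta),\Pi_K\eta\rangle .
\]
Take expectations, integrate by parts, and let $K\to\infty$ using (P1). We get
$\fd(t)\le\Theta(t)$. The flat solution satisfies $\E u_s=0$, so the Markov
property and Jensen's inequality give $\fd(t)\le\fd(s)+\fd(t-s)$. Averaging over
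$s$ gives the second claim. The last two follow from Lemma \ref{l:Ito} and
\eqref{e:var}.
\end{proof}

By Lemma \ref{l:trace} we can \emph{fix a time step} $r$ such that
\begin{equation}\label{e:r}
\tau/\Lambda'\le r\le2\tau/\Lambda',\qquad\Theta(r)\le C\ell .
\end{equation}
From now on $V_a=V^r_a$ and $\beta=\beta_r$.

\begin{lemma}\label{l:grad}
Let $\|a\|_\infty\le1$. Then $\Var\langle\nabla V_a(\eta),f\rangle\le4\lambda^2r^2\|f\|_2^2$
for every $f\in L^2(\T)$. Moreover, for $K\ge1/N$,
\[
\sum_{|k|>K,\ k_1\ne0}|k|^{-2}\,\Var\,\partial_kV_a(\eta)\le Cr^2|\T|\log\Lambda' .
\]
\end{lemma}

\begin{proof}
The first bound is the Gaussian Poincar\'e inequality together with Theorem
\ref{th:Hess}. We use it for $K<|k|\le K'$, where $K'^2=\ell/r$. These modes
contribute at most $Cr^2|\T|\log(2+K'/K)$.

For the other modes, note that $-\nabla^2V_1\le\nabla^2V_a\le\nabla^2V_1$. The
Hilbert--Schmidt norm of $\nabla^2V_a$ is therefore at most that of
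$\nabla^2V_1$. The Poincar\'e inequality then gives
\[
\sum_k\Var\,\partial_kV_a(\eta)\le\E\|\nabla^2V_1\|_{\rm HS}^2\le2\lambda r\,|\T|\,\Theta(r)\le Cr\ell\,|\T| .
\]
It remains to divide by $K'^2$.
\end{proof}

\section{The effective equation out of equilibrium}\label{s:effective}

\subsection{A priori bounds}

Call $\rho$ a \emph{kernel at scale $K$} if it is a $K$-smooth probability
density on $\T$ with $\int|x|\rho\le C/K$. Such a kernel satisfies
$\|\rho\|_\infty\le CK^2$, and its integral over any row is at most $CK$. For
$1/N\le K\le1$, an example $\varrho_K$ is obtained by periodising
$K^2\varrho(Kx)$, where $\varrho\geq0$ is a Schwartz function of mass one whose
Fourier transform is supported in the unit ball.

\begin{lemma}\label{l:apriori}
The following bounds hold under $\PP$.
\begin{itemize}
\item[\rm(i)] For all $t$ and $x$, $\|v_t(x)\|_p\le Cp\,\ell$.
\item[\rm(ii)] Let $t\ge\tau/\Lambda$, and let $\rho$ be a kernel at scale $K$
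with $K^2t\le C'$. Then $\M|\rho v_t|\le CD$ for large $N$, and
$\PP(\rho v_t(x)>D/2)$ is negligible.
\item[\rm(iii)] For $t\ge\ell^2$,
$\Var\langle a,v_t\rangle\le C\ell^3\sqrt t\,\|a\|_1\max_j\|a(\cdot,j)\|_1$.
\item[\rm(iv)] There is a number $m(t)$ such that
$|\E v_t(x)-m(t)|\le CD^{1/4}$ for all $x$. If $t\le\tau/\ell^{20}$, then also
$|\T|^{-1}\int|\E v_t-m(t)|\le C/\ell$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $v^\zeta$ and $v^\eta$ correspond to the data $\zeta$ and $\eta$, and let
$m(t)=\E v^\zeta_t(x)$, which does not depend on $x$. By (P1),
$|v-v^\zeta|\le2\|\ff\|_\infty\le CD^{1/4}$. This gives the first part of (iv).

The variances of $\zeta$ are at most $1$, so we can realise $\eta$ as $\zeta$ plus
an independent centred Gaussian field. By (P2),
\begin{equation}\label{e:Jensen}
v^\zeta\le\E[v^\eta\,|\,\zeta,\vec\xi\,],\qquad -\fd(t)\le m(t)\le0 .
\end{equation}
Lemma \ref{l:Ito} then gives $\|(v_t^\zeta(x))_+\|_p\le Cp\ell$ and
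$\|(\rho v_t^\zeta(x))_+\|_p\le Cp\sqrt{C'\ell}$. Since $\sqrt\ell\asymp D^{3/4}$,
the probability in (ii) is at most $Ce^{-cD^{1/4}}$, with $c$ depending on $C'$.
The other part of (ii) follows from the identity $|f|=2f_+-f$ and Lemma
\ref{l:trace}. In the same way, $\E|v_t^\zeta(x)|\le C\ell$.

For the lower tail we use the following inequality of Paouris and Valettas
\cite{PV}. If $f$ is an integrable convex function of a Gaussian vector, with
median $f_*$, then $f\le f_*-y\,\E(f-f_*)_+$ has probability at most
$Ce^{-cy^2}$. It implies $\|(f-\E f)_-\|_p\le C\sqrt p\,\E|f-\E f|$, a bound that
is stable under limits in $L^1$. By (P2) it applies to $v^\zeta_t(x)$, and (i)
follows. Then (iii) follows from (i) and Lemma \ref{l:local}.

It remains to prove the second part of (iv). Let $0\le a\le1$ and
$e=\partial_1\ff$. For $y\in\R$, put $f(y)=\E V_a^t(\zeta+ye)$ and
$f_\eta(y)=\E V^t_a(\eta+ye)$. Then $f$ is convex, $f\le f_\eta$, and
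$f(0)\ge-C\ell|\T|$. We have $f_\eta(0)=0$, and Lemma \ref{l:Ito} gives
\[
|f_\eta'(0)|=|\E[V^t_a(\eta)\langle\eta,e\rangle]|\le C|\T|\sqrt{t\ell/\tau}.
\]
Theorem \ref{th:Hess} gives $f_\eta''\le C|\T|t/\tau$. Therefore, with $y=\ell^2$,
\[
f(\pm1)-f(0)\le\frac{f_\eta(\pm y)-f(0)}y\le C|\T|\Big(\sqrt{t\ell/\tau}+\frac{ty}\tau+\frac\ell y\Big)\le\frac{C|\T|}\ell .
\]
By convexity, $f(1)-f(0)\ge-(f(-1)-f(0))$. Since
$f(1)-f(0)=\langle a,\E v_t-m(t)\rangle$, this proves the claim.
\end{proof}

Let $\sH(t)$ be the entropy of the law of $u_t$ relative to $\mu$, divided by
$|\T|$. If $f$ is the density, let $I_k=\E|\partial_k\log f|^2$ and
$\sI=|\T|^{-1}\sum_k|k|^2I_k$. In (B) we have $\sH'=-\frac12\sI$. By lower
semicontinuity, $\sH(t)+\frac12\int_s^t\sI\le\sH(s)$ in the limit. We claim that,
for $1/N\le K\le1$,
\begin{equation}\label{e:LSI}
\sH\le C\big(\sI/K^2+\M[(\Pi_Ku)^2]+K^2\log(KL)\big).
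\end{equation}
For the modes $|k|>K$, conditionally on the others, this is the Gaussian
logarithmic Sobolev inequality. For the remaining $d\le CK^2|\T|$ modes, the
Euclidean logarithmic Sobolev inequality bounds the relative entropy by
$\epsilon\sum I_k+C\sum\E u_k^2+\frac d2\log\frac1\epsilon$, for any
$\epsilon\le1$. We take $\epsilon=(KL)^{-2}$ and use $|k|\ge2\pi/L$.

\begin{lemma}\label{l:crude}
Under $\PP$, $\sH(t)\le C\ell^3/t$ for $t\ge1$.
\end{lemma}

\begin{proof}
By \eqref{e:datum}, $\sH(0)\le C\ell^3$. The modes of $z_t$ have variance at most
$1$, and its mean is $p_t\partial_1\ff$. Hence $\M[(\Pi_Kz_t)^2]\le CK^2$, and
Lemma \ref{l:apriori}(i) gives $\M[(\Pi_Ku_t)^2]\le CK^2\ell^2$. Take $K^2=A/t$
with $A$ a large constant and $t\ge A$. Average \eqref{e:LSI} over $[t,2t]$ to get
\[
\sH(2t)\le CA^{-1}\sH(t)+CA\ell^2/t .
\]
Choose $A$ so that $C/A\le\frac14$, and iterate.
\end{proof}

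Let $t_0\in[\tau/\Lambda,\tau/\ell^{20}]$ be a time to be chosen in Section
\ref{s:entropy}. By Lemma \ref{l:crude}, the total entropy at time $t_0$ is at
most $\Lambda^2$. So the density of the law of $u_{t_0}$, evaluated at $u_{t_0}$,
exceeds $e^{\Lambda^3}$ with probability at most $2/\Lambda$. Let $\PP'$ be $\PP$
conditioned on the complementary event. It is enough to prove Theorem
\ref{th:CLT} under $\PP'$.

We will use the following fact twice. If two laws satisfy $\nu'\le C\nu$, then
their total relative entropies satisfy
\begin{equation}\label{e:dom}
H(\nu'|\mu)\le C'\big(H(\nu|\mu)+1\big).
\end{equation}
In particular, $t_0\sH(t_0)\le C\ell^3$ under $\PP'$.

\subsection{One step of the dynamics}

Fix a large constant $A\geq4T$. In this subsection we work on a \emph{slab}
$[t_*,2t_*]$ with $t_*\ge t_0$. We set $K^2=A/t_*$ and $\Pi=\Pi_K$, and let $\rho$
be a kernel at scale $K$. Constants do not depend on $A$ unless this is
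indicated, but negligible quantities may. Note that $rK^2$ is negligible and that
$K^2|\T|\le\Lambda^2$.

The underlying law is $\PP'$, possibly multiplied by a density that is bounded by
$3$ and measurable at time $t_*$. The upper bounds on moments and tails in Lemma
\ref{l:apriori} remain valid up to constants. Moreover, the law of $u_t$ has a
density bounded by $6e^{\Lambda^3}$ for $t\ge t_*$. By H\"older's inequality, any
functional $F$ of $u_t$ and the subsequent noise satisfies
\begin{equation}\label{e:transfer}
\|F\|_q\le C\,\|F\|_{L^{q\Lambda^3}\text{ (stationary)}}.
\end{equation}
The bounds of Lemmas \ref{l:Ito} and \ref{l:condvar} thus hold out of
equilibrium, at the price of a factor $\Lambda^C$.

Let $\gamma$ be an independent white noise on the modes $|k|\le K$, including
those with $k_1=0$, normalised to have pointwise variance $1$. Its only role is to
make a joint entropy finite. Set
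\[
Y_t=\Pi v_t+p_{t-t_*}\gamma,\qquad\bar v_t=\rho Y_t,\qquad g_t=\partial_1\bar v_t,\qquad\cY_t=\sigma(\Pi u_t,Y_t).
\]
From now on, $I_k$ and $\sI$ denote the Fisher informations in the variables $u_k$
of the \emph{joint} law of $(u_t,Y_t)$, relative to $\mu\otimes\mathrm{Leb}$. They
dominate those of the law of $u_t$. The two quantities that measure our errors are
\[
\sG(t)=\M[g_t^2],\qquad\sR(t)=K^2\log\Lambda'+\sI(t)/K^2 .
\]
By Lemma \ref{l:apriori}(i) and the bound on the number of modes, every fixed
moment of $\|\bar v\|_\infty$ and of $\|g\|_\infty/K$ is at most $\Lambda^C$.

\begin{lemma}\label{l:Fisher}
On the slab, the following hold.
\begin{itemize}
\item[\rm(i)] $\int_{t_*}^{2t_*}\sR\,dt\le CA^{-1}t_*\sH(t_*)+C_A\log\Lambda'$.
\item[\rm(ii)] $\M[(\rho u-g)^2]\le CK^2$ and
$\M[(\Pi u-g)^2]+K^{-2}\M[|\nabla g|^2]\le C\sR$.
\item[\rm(iii)] $\sH\le C(\sG+\sR)$.
\item[\rm(iv)] At each time there is a coupling of $(u_t,Y_t)$ with some
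$\eta\sim\mu$, independent of $\cY_t$, such that $e=(1-\Pi)(u_t-\eta)$ satisfies
$\M[|\nabla e|^2]\le\sI$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We have $\partial_tY=\frac12\Delta Y+\lambda\Pi\wick{u^2}$. In (B), the
non-linear drift of $(u,Y)$ preserves $\mu\otimes\mathrm{Leb}$. The linear drift
of $Y$ has divergence $-\frac12\sum_{|k|\le K}|k|^2$. The joint entropy equals
$|\T|\sH-h(Y|u)$, where $h(Y|u)$ is the conditional differential entropy. Its
derivative is therefore at most $|\T|(-\frac12\sI+CK^4)$.

Let $d$ be the number of modes of $Y$. At time $t_*$, the presence of $\gamma$
gives $h(Y|u)\ge\frac d2\log(2\pi e|\T|/d)$. At time $2t_*$, we have
$\E\|Y\|_2^2\le\Lambda^C|\T|$, uniformly in $m$ by \eqref{e:transfer}. Hence
$h(Y|u)\le\frac d2\log(2\pi e\Lambda^C|\T|/d)$. It follows that
\[
\int_{t_*}^{2t_*}\sI\,dt\le2\sH(t_*)+CK^2\log\Lambda+CK^4t_* .
\]
This passes to the limit by lower semicontinuity, and gives (i).

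(ii) The first bound holds because $\rho u-g=\rho z-\partial_1\rho\,p_{t-t_*}\gamma$.
Integration by parts gives $\E u_k^2\le2+I_k$, so
$\M[|\nabla\Pi u|^2]\le CK^4+\sI$. The second bound follows, since the multiplier
of $1-\rho$ is at most $C|k|/K$.

(iii) This follows from \eqref{e:LSI} and (ii).

(iv) Condition on $\cY_t$ and order the modes $|k|>K$ by increasing $|k|$. Use the
Knothe coupling, which transports each conditional law in turn to the standard
Gaussian law. By Talagrand's inequality \cite{Tal} and the logarithmic Sobolev
inequality, for every $y>K$,
\[
\sum_{|k|\ge y}\E(u_k-\eta_k)^2\le\sum_{|k|\ge y}I_k .
\]
For $y\le K$ the same holds with both sums restricted to $|k|>K$. Integrate with
respect to $d(y^2)$, and sample $\Pi\eta$ independently.
\end{proof}

The next proposition identifies the drift in \eqref{e:heur}.

\begin{proposition}\label{p:drift}
Let $a$ be $K$-smooth and $\cY_t$-measurable, with $\|a\|_\infty\le1$. Then
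\[
\Big|\,|\T|^{-1}\E V_a(u_t)-\M[a\,\beta u_t]-\lambda r\,\M[a\,g_t^2]\,\Big|\le Cr\big(\sqrt{\sG\sR}+\sR\big).
\]
\end{proposition}

\begin{proof}
Use the coupling of Lemma \ref{l:Fisher}(iv). Write $u_t=\eta+g+e'$, where
$e'=(\Pi u_t-g)-\Pi\eta+e$. Then $\M[e'^2]\le C\sR$, and
\begin{equation}\label{e:expand}
V_a(u_t)=V_a(\eta)+\langle\nabla V_a(\eta),\Pi u_t\rangle-\langle\nabla V_a(\eta),\Pi\eta\rangle
+\langle\nabla V_a(\eta),e\rangle+\cB_a(\eta;g+e').
\end{equation}
Conditionally on $\cY_t$, the functions $a$, $g$ and $\Pi u_t$ are fixed, and
$\eta\sim\mu$. We treat the five terms in turn.

The first term has mean zero, and the second has conditional mean
$\langle a,\beta u_t\rangle$. The conditional mean of the third is
$-\E\tr(\Pi\nabla^2V_a)$, which is $O(rK^2|\T|)$ by Theorem \ref{th:Hess}. In the
fourth, the conditional mean of $\nabla V_a(\eta)$ is $K$-smooth, hence orthogonal
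to $e$. Lemma \ref{l:grad} and Cauchy--Schwarz then bound its expectation by
$Cr|\T|\sqrt{\sI\log\Lambda'}\le Cr|\T|\sR$.

For the fifth term, Theorem \ref{th:Hess} gives
\[
|\cB_a(\eta;g+e')-\cB_a(\eta;g)|\le2\lambda r\,(\|g\|_2+\|e'\|_2)\,\|e'\|_2 .
\]
It remains to show that
$\E|\cB_a(\eta;g)-\lambda r\langle a,g^2\rangle|\le\varepsilon_NrK^2|\T|$. Writing
$a=(a+1)-1$, we may assume $a\ge0$. By Lemma \ref{l:Breg}, it is then enough to
prove that, for $3K$-smooth and $\cY_t$-measurable $b$ and $f$, and $s\in[0,1]$,
\begin{equation}\label{e:Q}
\E\big[|\langle Q_b(\eta+sg)-b,f\rangle|\,\big|\,\cY_t\big]\le CrK^2|\T|\big(D+\|g\|_\infty/K\big)\|b\|_\infty\|f\|_\infty .
\end{equation}
Indeed, we apply this with $(b,f)$ equal to $(a,g^2)$, $(ag,g)$ and $(ag^2,1)$,
and use the moment bounds on $\|g\|_\infty/K$.

To prove \eqref{e:Q}, recall that $Q_b=p_rb-\nabla V_{\partial_1b}$, and that
$\|\partial_1b\|_\infty\le3K\|b\|_\infty$. The term $p_rb-b$ has $L^2$ norm at
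most $CrK^2\|b\|_2$. By Theorem \ref{th:Hess}, we may replace $\eta+sg$ by $\eta$.
By the first bound of Lemma \ref{l:grad}, we may then replace
$\langle\nabla V_{\partial_1b}(\eta),f\rangle$ by its mean. The row averages of
$f$ do not contribute to this mean, by translation invariance in $x_1$. The mean
thus equals $\langle\partial_1b,\beta f\rangle$, which \eqref{e:beta} bounds by
$CrDK^2\|b\|_2\|f\|_2$.
\end{proof}

We now turn to the size of the noise.

\begin{proposition}\label{p:noise}
Let $a,\psi$ be deterministic and bounded by $\kappa$, with $a$ being $K$-smooth.
Let $F=\langle a,v_r\rangle+\int_0^r\langle\psi_s,d\vec\xi_s\rangle$ and
$\Sigma(u)=\E[F^2|u_0=u]$. Then
\[
\E\big|\Sigma(u_t)-\E_\mu F^2\big|\le o(rD)\,\|a\|_2^2+\varepsilon_N\,r\kappa^2|\T|\,\big(1+|\T|(\sG+\sR)\big).
\]
Moreover, the time average of $|\T|(\sG+\sR)$ over the slab is at most $\Lambda^C$.
\end{proposition}

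\begin{proof}
Take $\kappa=1$. We have $\Sigma=\Var(F|u_0)+V_a^2$. By Lemma \ref{l:condvar} and
\eqref{e:transfer}, the conditional variance evaluated at $u_t$ is within
$\varepsilon_Nr|\T|$ of its stationary mean in $L^1$. By \eqref{e:var},
$\E V_a(\eta)^2=o(rD)\|a\|_2^2$. It therefore suffices to bound the second moment
of $\delta=V_a(u_t)-V_a(\eta)$.

We estimate the last four terms of \eqref{e:expand} in absolute value. By
\eqref{e:beta} and Lemma \ref{l:grad},
$\E\|\Pi\nabla V_a(\eta)\|_2^2\le Cr^2D^2K^2|\T|$. Together with the bounds in the
previous proof, this gives $\E|\delta|\le CrD|\T|(\sG+\sR)$. Lemma \ref{l:Ito} and
\eqref{e:transfer} give $\E|\delta|^3\le\Lambda^C(r|\T|)^{3/2}$. Now use
$\E\delta^2\le(\E|\delta|\,\E|\delta|^3)^{1/2}$ and the fact that $r/|\T|$ is
negligible.

The last claim follows from $\sG\le CK^2\ell^2$, Lemma \ref{l:Fisher}(i), and the
monotonicity of $\sH$.
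\end{proof}

The following is the form of \eqref{e:heur} that we will iterate.

\begin{proposition}\label{p:convex}
Let $\Gamma$ be a smooth convex function with $|\Gamma'|\le C$ and
$\Gamma''\le C/D$. Let $S$ be a probability kernel and $w=S\bar v$. For every
$\kappa>0$ and large $N$,
\begin{align*}
\M[\Gamma(S\rho v_{2t_*})]-\M[\Gamma(S\rho v_{t_*})]\le{}&\int_{t_*}^{2t_*}\M\Big[\lambda\Gamma'(w)\,S(g^2)-\frac D2\Gamma''(w)(\partial_1w)^2\Big]dt\\
&+\int_{t_*}^{2t_*}(\kappa\,\sG+C_\kappa\sR)\,dt .
\end{align*}
\end{proposition}

\begin{proof}
Let $F(t)=\M[\Gamma(w_t)]$. Removing $\gamma$ changes $F$ by $O(1)$. By Lemma
\ref{l:Ito} and \eqref{e:transfer}, $F$ varies by a negligible amount over a time
$r$. Since $\int\sR\,dt\ge A\log\Lambda'$, it is enough to bound
$\int_{t_*}^{2t_*}r^{-1}(F(t+r)-F(t))\,dt$.

We have $w_{t+r}-w_t=(p_r-1)w_t+S\rho v^{[t]}_r$, where $v^{[t]}$ is defined by
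\eqref{e:v} for the process restarted at time $t$. By Taylor's formula,
\[
F(t+r)-F(t)\le\M[\Gamma'(w)(p_r-1)w]+|\T|^{-1}\E V_a(u_t)+\frac CD\,\M[(w_{t+r}-w_t)^2].
\]
Here $a=(S\rho)^*\Gamma'(w_t)$ is bounded, $K$-smooth and $\cY_t$-measurable.

The first term is non-positive, because
$\Gamma'(w)(p_rw-w)\le\Gamma(p_rw)-\Gamma(w)$ and
$\int\Gamma(p_rw)\le\int\Gamma(w)$.

In the third term, $(p_r-1)w_t$ contributes at most $\varepsilon_NrK^2$. For the
rest, apply Proposition \ref{p:noise} and \eqref{e:var} to the translates of
$S\rho$. The time average of $\M[(S\rho v_r^{[t]})^2]$ is then at most $CrDK^2$.
So the third term contributes at most $CA$ to the integral.

To the second term we apply Proposition \ref{p:drift}. By \eqref{e:beta},
$\beta=\frac12rD\,\partial_1(1+\epsilon)$ on the modes $|k|\le K$, where the
multiplier $\epsilon$ is uniformly $o(1)$. Integrating by parts and using Lemma
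\ref{l:Fisher}(ii), we get
\begin{align*}
\M[a\,\beta u]&=-\tfrac12rD\,\M\big[\Gamma''(w)\,\partial_1w\,(1+\epsilon)S\rho u\big]\\
&=-\tfrac12rD\,\M[\Gamma''(w)(\partial_1w)^2]+r\,O\big(o(1)\sG+\sqrt{\sG\sR}\big).
\end{align*}
Finally, $\M[ag^2]=\M[\Gamma'(w)S\rho(g^2)]$, and
\[
\M|\rho(g^2)-g^2|\le CK^{-1}\M|\nabla(g^2)|\le C\sqrt{\sG\sR}.
\]
Young's inequality concludes the proof.
\end{proof}

\section{Relaxation of the entropy}\label{s:entropy}

Let $W=\lceil6\log_2\ell\rceil$ and $J=\lceil(\log\ell)^{3/2}\rceil$, and choose
$t_0=2^{-WJ}T\tau$. For large $N$, this time lies in
$[\tau/\Lambda,\tau/\ell^{20}]$.

\begin{theorem}\label{th:entropy}
Under $\PP'$, $\sH(t)\le C(\log\ell)^5/t$ for all
$t\in[\tau/\ell^{20},T\tau]$.
\end{theorem}

The total entropy at macroscopic times is therefore at most
$C\sqrt D(\log\ell)^5$. It may still diverge, so Theorem \ref{th:CLT} does not
reduce to the case of absolutely continuous data.

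\begin{proof}
Let $t_n=2^nt_0$ and $K_n^2=A/t_n$. On the slab $[t_n,t_{n+1}]$ we use
$\rho_n=\varrho_{K_0}*\cdots*\varrho_{K_n}$, which is a kernel at scale $K_n$. Put
\[
\cH_n=t_n\sH(t_n),\qquad\cE_n=\int_{t_n}^{t_{n+1}}\sG\,dt .
\]
Since $\sH$ is non-increasing, parts (i) and (iii) of Lemma \ref{l:Fisher} give,
for $A$ large,
\begin{equation}\label{e:Hn}
\cH_{n+1}\le\tfrac14\cH_n+C\cE_n+C_A\log\Lambda' .
\end{equation}
By Lemma \ref{l:Fisher}(i), the error in Proposition \ref{p:convex} on this slab
is at most $\kappa\cE_n+C_\kappa(\cH_n/A+C_A\log\Lambda')$.

Group the slabs into $J$ blocks of $W$ consecutive ones. For the $j$-th block,
define
\[
H_j=\cH_{jW},\qquad E_j=\sum_{n=jW}^{(j+1)W-1}\cE_n,\qquad X_j=\rho_{jW}v_{t_{jW}},\qquad m_j=\M[X_j].
\]
Write $\mathrm F$ for any quantity bounded by $C_{\kappa,A}(\log\ell)^5$; this
includes $W\log\Lambda'$. By \eqref{e:Hn},
\begin{equation}\label{e:Hj}
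H_{j+1}\le\tfrac14H_j+CE_j+\mathrm F ,
\end{equation}
and the sum of the $\cH_n$ over the block is at most $C(H_j+E_j)+\mathrm F$.
Given $\kappa$, we take $A$ large. The sum of the errors of Proposition
\ref{p:convex} over the block is then at most
\[
\Err_j=2\kappa(E_j+H_j)+\mathrm F .
\]
We now apply that proposition with three choices of $\Gamma$.

\medskip\noindent\emph{Step 1: the mean.} Take $\Gamma(x)=-x$ and $S=\delta_0$.
Summing over the block,
\begin{equation}\label{e:mean}
m_{j+1}-m_j\ge\lambda E_j-\Err_j .
\end{equation}

\noindent\emph{Step 2: the exponential.} Let $\phi(x)=D\phi_1(x/D)$. Here
$\phi_1$ is smooth and convex, with bounded first and second derivatives, and
$\phi_1(y)=e^{2\lambda y}$ for $y\le1$. Take $\Gamma=\phi$ and $S=\delta_0$. The
integrand in Proposition \ref{p:convex} is
$(\lambda\phi'-\frac D2\phi'')(\bar v)\,g^2$, which vanishes where $\bar v\le D$.
By Lemma \ref{l:apriori}(ii) and the moment bounds on $g$, the rest contributes a
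negligible amount. Passing from $\rho_n$ to $\rho_{n+1}$ only decreases
$\M[\phi(\cdot)]$, by Jensen's inequality. Hence
\[
\M[\phi(X_{j+1})]\le\M[\phi(X_j)]+\Err_j .
\]
Define the Jensen gap $\Phi_j=\M[\phi(X_j)]-\phi(m_j)\ge0$. By Lemma
\ref{l:apriori}(ii), $|m_j|\le CD$, and $c\le\phi'\le C$ on this range. Combining
with \eqref{e:mean}, we obtain
\begin{equation}\label{e:fill1}
\Phi_{j+1}+cE_j\le\Phi_j+C\,\Err_j .
\end{equation}

\noindent\emph{Step 3: averaging over the rows.} Take
$\Gamma(x)=\sqrt{D^2+(x-m_j)^2}-D$. On the $n$-th slab of the block, choose $S$ so
that $S\rho_n=\rho_{(j+1)W}$. Summing over the block,
\[
\M[\Gamma(X_{j+1})]\le\M[\Gamma(\rho_{(j+1)W}v_{t_{jW}})]+\lambda E_j+\Err_j .
\]
The field in the first term on the right has mean $m_j$, and
$\Gamma(x)\le(x-m_j)^2/D$. We use $\PP'\le2\PP$ and parts (iii) and (iv) of Lemma
\ref{l:apriori}. They bound this term by
\[
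\frac CD\Big(\ell^3\sqrt{t_{jW}}\,K_{(j+1)W}+D^{1/2}\Big)=\frac CD\Big(\ell^3\sqrt{A\,2^{-W}}+D^{1/2}\Big)\le1 .
\]
On the other hand, convexity gives
\[
\Phi_{j+1}\le\M\big[\phi(X_{j+1})-\phi(m_j)-\phi'(m_j)(X_{j+1}-m_j)\big]\le C\,\M[\Gamma(X_{j+1})].
\]
The last step holds because $|\phi'|\le C$ and $\phi''\le C/D$. Therefore
\begin{equation}\label{e:fill2}
\Phi_{j+1}\le CE_j+C\,\Err_j .
\end{equation}

\noindent\emph{Step 4: contraction.} Add $\epsilon$ times \eqref{e:fill2} and
$2\epsilon$ times \eqref{e:Hj} to \eqref{e:fill1}. The constants $c,C$ in these
inequalities do not depend on $\kappa$ or $A$. We choose first $\epsilon\le1$
small, then $\kappa$ small, and then $A$ large. This gives
\[
(1+\epsilon)\big(\Phi_{j+1}+\epsilon H_{j+1}\big)+\tfrac c2E_j\le\Phi_j+\epsilon H_j+\mathrm F .
\]
By Lemmas \ref{l:apriori}(ii) and \ref{l:crude} and by \eqref{e:dom},
$\Phi_0+H_0\le C\ell^3$. Hence $H_j+E_j\le C(\log\ell)^5$ for $J/2\le j<J$. By
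\eqref{e:Hn}, the same bound holds for every $\cH_n$ in these blocks. They cover
$[\tau/\ell^{20},T\tau]$, and $\sH$ is non-increasing.
\end{proof}

\section{The superdiffusive Central Limit Theorem}\label{s:CLT}

\begin{proof}[Proof of Theorem \ref{th:CLT}]
We take $T$ larger than twice all the macroscopic times involved. The modes that
are constant in $x_1$ vanish on both sides, so we assume that the test functions
have none. Note that
\begin{equation}\label{e:test}
\|\varphi^N\|_2\le C,\qquad\|\partial_1\varphi^N\|_2^2\le\frac C{\tau D},\qquad
\|\partial_1\varphi^N\|_\infty\le\frac C{D^{1/4}|\T|}.
\end{equation}

\medskip\noindent\emph{Part I: the initial layer.} Let $s=\tau/\ell^{20}$. We have
\[
\langle\varphi^N,u_s-u_0\rangle=\langle\varphi^N,z_s-u_0\rangle-\langle\partial_1\varphi^N,v_s\rangle .
\]
Under $\PP$, the first term tends to $0$ in $L^2$, because $s/\tau\to0$. By Lemma
\ref{l:apriori}(iii), the second has variance at most $C\ell^3\sqrt{s/\tau}$. By
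Lemma \ref{l:apriori}(iv), its mean is $O(1/\ell)$, since $\partial_1\varphi^N$
has integral zero. So $\langle\varphi^N,u_s-u_0\rangle\to0$ in probability, under
$\PP$ and under $\PP'$. By \eqref{e:datum}, the Fourier modes of $U^N_0$ converge
jointly in law to those of $U_0$.

\medskip\noindent\emph{Part II: the evolution.} Let $s\le s_1<s_2\le T\tau/2$.
Multiply $\PP'$ by a density that is bounded by $3$ and measurable at time $s_1$,
and let $\E$ denote expectation under the new law.

Let $\mathsf S=p_r+\partial_1\beta$. By \eqref{e:beta}, this is a real multiplier.
On the mode $k=(2\pi n_1/L,2\pi n_2/N)$, with $n$ fixed, it satisfies
$\mathsf S(k)=1-(2\pi^2|n|^2+o(1))\,r/\tau$. Define
\[
\varphi_t=\mathsf S^{(s_2-t)/r}\varphi^N,\qquad X_t=\langle\varphi_t,u_t\rangle,\qquad
f(t)=e^{\|\varphi_t\|_2^2/2}\,\E e^{iX_t}.
\]
We claim that
\begin{equation}\label{e:goal}
f(s_2)-f(s_1)\to0,
\end{equation}
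uniformly in the choice of the density.

Cover $[s_1,s_2]$ by $O(\log\ell)$ slabs, starting from $s_1$. On each of them use
$\rho=\varrho_K$, with $A$ so large that $\varphi^N$ is $K$-smooth. By Theorem
\ref{th:entropy} and \eqref{e:dom}, $t\,\sH(t)\le C(\log\ell)^5$ under the new
law. The entropy inequality gives $\M[(\Pi u)^2]\le C(\sH+K^2)$. By parts (i) and
(ii) of Lemma \ref{l:Fisher}, we deduce
\begin{equation}\label{e:budget}
\int_{s_1}^{s_2}(\sG+\sR)\,dt\le C(\log\ell)^6 .
\end{equation}

Let $a=-\partial_1\varphi_{t+r}$. Since $\varphi_t=\mathsf S\varphi_{t+r}$,
Duhamel's formula gives
\[
\delta_t:=X_{t+r}-X_t=F-\langle a,\beta u_t\rangle .
\]
Here $F$ is as in Proposition \ref{p:noise}, for the process restarted at time
$t$, and $\kappa^2|\T|\le C/\tau$. By \eqref{e:transfer} and \eqref{e:test},
\[
\|\langle a,\beta u_t\rangle\|_3\le\Lambda^Cr/\tau,\qquad\|\delta_t\|_3\le\Lambda^C(r/\tau)^{1/2}.
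\]
We expand $e^{iX_{t+r}}=e^{iX_t}(1+i\delta_t-\frac12\delta_t^2)+O(|\delta_t|^3)$.
The remainder has expectation at most $\varepsilon_Nr/\tau$.

For the first-order term, the conditional mean of $\delta_t$ is
$V_a(u_t)-\langle a,\beta u_t\rangle$. The variable $X_t$ is $\cY_t$-measurable.
We apply Proposition \ref{p:drift} to the real and imaginary parts of $ae^{iX_t}$,
and use \eqref{e:test}. This gives
\[
|\E[e^{iX_t}\delta_t]|\le Cr\,D^{-1/4}(\sG+\sR).
\]
By \eqref{e:budget}, its integral against $dt/r$ is at most
$CD^{-1/4}(\log\ell)^6$, which tends to $0$.

For the second-order term, note that at stationarity
\[
\E_\mu\delta_t^2=\|\varphi_{t+r}\|_2^2+\|\varphi_t\|_2^2-2\langle\varphi_{t+r},\mathsf S\varphi_t\rangle
=\|\varphi_{t+r}\|_2^2-\|\varphi_t\|_2^2=O(r/\tau).
\]
Replacing $\delta_t^2$ by $F^2$ costs $\varepsilon_Nr/\tau$. By Proposition
\ref{p:noise} and \eqref{e:test},
\[
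\int_{s_1}^{s_2}\Big|\E[e^{iX_t}\delta_t^2]-\big(\|\varphi_{t+r}\|_2^2-\|\varphi_t\|_2^2\big)\E e^{iX_t}\Big|\,\frac{dt}r\to0 .
\]
Together these estimates give $\int_{s_1}^{s_2}|f(t+r)-f(t)|\,dt/r\to0$. Since $f$
varies by a negligible amount over a time $r$, \eqref{e:goal} follows.

\medskip\noindent\emph{Part III: finite-dimensional distributions.} Any random
variable $Z$ with $|Z|\le1$ that is measurable at time $s_1$ is a bounded linear
combination of the densities allowed in Part II. So \eqref{e:goal} gives, under
$\PP'$,
\[
\E\big[Ze^{i\langle\varphi^N,u_{s_2}\rangle}\big]
=e^{-\frac12(\|\varphi^N\|_2^2-\|\varphi_{s_1}\|_2^2)}\,\E\big[Ze^{i\langle\varphi_{s_1},u_{s_1}\rangle}\big]+o(1).
\]
If $(s_2-s_1)/\tau\to\theta$, the Fourier coefficients of $\varphi_{s_1}$ converge
to those of $e^{\theta\Delta/2}\varphi$. The display is then, in the limit, the
formula for the conditional characteristic function of $U$ after a time $\theta$.

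We first apply it with $s_1=s$. With Part I, this gives the joint convergence of
the modes at time $0$ and at any one later time. In particular these modes are
tight at every fixed time. We then apply it between consecutive times, and
conclude by induction on their number.
\end{proof}

\appendix
\section{The replacement sums}\label{a:sums}

\begin{lemma}\label{l:sums}
If $\sD_*$ is large enough, then \eqref{e:sums} holds for every configuration and
every $i$, uniformly in $m\ge2$ and in $N$ large.
\end{lemma}

\begin{proof}
Let $\se,\sD$ refer to the configuration before the splitting, and
$\se',\se_1',\sD'$ to the one after it. Write $y=|2\sin(q_2/2)|$ and
$\sD_y=\sD(\se+y^2)$. In this proof, constants do not depend on $\sD_*$.

Since $\se\ge c/\tau$, we have $N\sqrt\se\ge c$, and $\sD\le CD$ for large $N$.
For sharp $q$, we have $\se'\asymp\se+|q|^2$ and $\se'_1\ge q_1^2/2$. As
$\cG\le1/\se'$, the third bound in \eqref{e:sums} is immediate.

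The function $\sD^{3/2}$ is Lipschitz in the variable $\log\se$. Hence, with
$\mathsf l=1+\log_+(q_1^2/(\se+y^2))$,
\begin{equation}\label{e:slow}
|\sD'/\sD_y-1|\le C\,\mathsf l\,\sD_y^{-3/2},\qquad\sD'\ge c\,\sD_y/\mathsf l .
\end{equation}
Since $\cG^{-1}\ge c(\se+y^2+\sD'q_1^2)$, it follows that
\[
\frac1L\sum_{q_1}\cG\le C\big(\sD_y(\se+y^2)\big)^{-1/2}.
\]
Put $y_*=\sD\sqrt\se$. The values of $q_2$ with $y\le y_*$ contribute
$O(\sD^{-1/2}\log\sD)$ to $\Sigma_i\cG$. Those with $y\ge1$ contribute $O(1)$, and
so does the region $|q_1|\ge1$, which contains all the terms affected by the
cut-off when $y_*<1$. The same is true for the second sum in \eqref{e:sums},
because $\sD'\se_1'\cG\le1$. If $y_*\ge1$, then $\sD=\sD_*+O(1)$ and there is
nothing more to prove.

Now let $y_*<y<1$. Every $q_1$ is then sharp, and
\[
\se'=y^2+q_1^2+O(\sqrt\se\,|q|),\qquad\se_1'=q_1^2+O(\sqrt\se\,|q_1|+\se).
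\]
By \eqref{e:slow}, we may replace $\cG$ by $(y^2+\sD_yq_1^2)^{-1}$. The relative
error is at most $C\mathsf l^2(\sqrt{\sD\se}/y+\sD_y^{-3/2})$, and powers of
$\mathsf l$ change the sums over $q_1$ only by constants. Replacing the sum over
$q_1$ by an integral, and restoring the two excluded values $q_1=0$ and
$q_1=p_{i,1}$, gives a further relative error $O(\sqrt{\sD_y}/(Ly))=O(1/(Ny))$.
With relative errors $O(\sqrt{\sD\se}/y+\sD_y^{-3/2}+1/(Ny))$, we thus have
\[
\frac1L\sum_{q_1}\cG\simeq\frac1{2y\sqrt{\sD_y}},\qquad
\frac1L\sum_{q_1}\sD'^{3/4}\se_1'\cG^2\simeq\frac{\sD_y^{3/4}}{4y\,\sD_y^{3/2}} .
\]

We sum over $q_2$, replace $\sD_y$ by $\sD(y^2)$, and change variables using
\[
d\sD(y^2)=-\frac{2\lambda^2}\pi\,\frac{dy}{y\sqrt{\sD(y^2)}} .
\]
All the errors add up to $O(1)$, including that of the Riemann sum in $q_2$. Indeed
$\sqrt{\sD\se}/y_*\le1$, $Ny_*\ge c$, and $\int_1^\infty x^{-3/2}dx<\infty$. Since
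$\sD(y_*^2)=\sD+O(1)$, we obtain
\[
\Sigma_i\cG=\sD-\sD_*+O(1),\qquad
\Sigma_i\big(\sD^{3/4}\se_1\cG^2\big)\le\frac12\int_{\sD_*}^{\sD}x^{-1/4}dx+C\le\frac23\sD^{3/4}+C .
\]
For $\sD_*$ large, the last expression is at most $\frac34\sD^{3/4}$.
\end{proof}

\end{document}
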